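\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\begin{document}

\title[The integral Hodge conjecture and isogenies]{The integral Hodge conjecture and isogenies of very general abelian varieties}
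\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C30, 14K02, 14H40}
\keywords{Abelian varieties, integral Hodge conjecture, Jacobians, harmonic volume}

\begin{abstract}
We show that a very general complex abelian variety of dimension $g \geq 4$, with a polarization of type $(d_1, \dots, d_g)$, satisfies the integral Hodge conjecture in degree four exactly when $d_3/d_1$ is even. We also give an obstruction in higher degrees, and prove that no member of its isogeny class is a direct factor of a product of Jacobians.
\end{abstract}

\maketitle

\section{Introduction}
In this note we study how the integral Hodge conjecture varies within an isogeny class of complex abelian varieties. A smooth projective variety $X$ is said to satisfy this conjecture in degree $2k$ if every class of type $(k,k)$ in $H^{2k}(X,\Z)$ is algebraic, that is, an integral linear combination of classes of subvarieties.

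Let $(A,L)$ be a polarized abelian variety of dimension $g$ and type $(d_1, \dots, d_g)$, where $d_1 \mid \dots \mid d_g$. The \emph{minimal classes}
\[\gamma_k = \frac{c_1(L)^k}{k!\, d_1 \cdots d_k} \in H^{2k}(A,\Z)\]
are integral and indivisible. If $(A,L)$ is very general, then $\gamma_k$ generates the group of integral Hodge classes of degree $2k$ \cite{mattuck}, so the conjecture asks whether $\gamma_k$ is algebraic.

The answer is yes when $g \leq 3$, by work of Grabowski \cite{grabowski}. Engel, de Gaay Fortman and Schreieder \cite{egs} showed, using degenerations attached to regular matroids, that the answer is no for a very general \emph{principally} polarized $A$ with $g \geq 4$ and $2 \leq k \leq g-1$: only even multiples of $\gamma_k$ can be algebraic. Every polarization type occurs in the isogeny class of such an $A$. Their result passes through isogenies of odd degree, and so applies whenever $d_g/d_1$ is odd. It does not pass through isogenies of even degree, and our main result shows that the answer really does change.

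\begin{theorem}\label{main}
Let $A$ be a very general polarized abelian variety of type $(d_1, \dots, d_g)$, with $g \geq 4$. Then $A$ satisfies the integral Hodge conjecture in degree four if and only if $d_3/d_1$ is even. If $d_3/d_1$ is odd, the group of algebraic classes in $H^4(A,\Z)$ is generated by $2\gamma_2$.
\end{theorem}

The negative half of Theorem \ref{main} has an analogue in higher degrees.

\begin{theorem}\label{alldegrees}
Let $A$ be as in Theorem \ref{main}, and let $2 \leq k \leq g-1$. If $d_{k+1}/d_{k-1}$ is odd, then no odd multiple of $\gamma_k$ is algebraic.
\end{theorem}

So the conjecture can only hold when the polarization is far from principal:

\begin{corollary}
If $A$ is as in Theorem \ref{main} and satisfies the integral Hodge conjecture in all degrees, then $2^{\lfloor (g-1)/2 \rfloor}$ divides $d_g/d_1$.
\end{corollary}

\begin{proof}
By Theorem \ref{alldegrees}, each of the integers $d_3/d_1, d_5/d_3, \dots$ is even.
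\end{proof}

In dimension four, Prym varieties give a positive result for curves as well.

\begin{theorem}\label{fourfolds}
Let $A$ be a very general polarized abelian fourfold with $d_4/d_3$ even. Then $\gamma_3$ is algebraic. If $d_3/d_1$ is also even, then $A$ satisfies the integral Hodge conjecture in all degrees.
\end{theorem}

\begin{example}
For a fourfold, only degrees four and six are in question, and all four possibilities occur in a single very general isogeny class. The conjecture fails in both degrees for type $(1,1,1,1)$ and holds in both for type $(1,1,2,4)$. For type $(1,1,1,2)$ it fails only in degree four. For the dual abelian variety, which has type $(1,2,2,2)$, it fails only in degree six.
\end{example}

The algebraicity of curve classes is closely tied to the question of whether an abelian variety is a direct factor of a product of Jacobians; see Beckmann--de Gaay Fortman \cite{bg} and Voisin \cite{voisin2}. By \cite{egs}, a very general principally polarized $A$ of dimension $g \geq 4$ is not such a factor. In view of Theorem \ref{fourfolds}, one may wonder whether this too can be repaired by an isogeny. De Gaay Fortman and Schreieder \cite{gs} proved that no power of $A$ is isogenous to a product of Jacobians. They deduced that if $B$ is isogenous to a power of $A$, and $\Hom(A,B') = 0$, then $B \times B'$ is not isomorphic to a product of Jacobians. For small powers, we remove the hypothesis on $B'$.

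\begin{theorem}\label{factor}
Let $A$ be a very general polarized abelian variety of dimension $g$, and let $B$ be isogenous to $A^n$, where $n \geq 1$ and $g > n(2n+1)$. If multiplication by $N$ on $B$ factors through a product of Jacobians, then $N$ is even. Moreover, the integral Hodge conjecture fails for one-cycles on $B \times \hat B$.
\end{theorem}

The case $n = N = 1$ reads as follows.

\begin{corollary}
If $A$ is very general of dimension $g \geq 4$, then no abelian variety isogenous to $A$ is a direct factor of a product of Jacobians.
\end{corollary}

Our obstruction comes from the harmonic volume of B.\ Harris \cite{harris}, which attaches an element of $\R/\Z$ to a cycle and a tuple of integral harmonic $1$-forms. For suitable tuples, the infinitesimal method of Green and Voisin \cite{green, voisin1} shows that the volume stays constant as $A$ varies; for abelian varieties this kind of rigidity goes back to Nori \cite{nori}. An isoperimetric estimate then shows that the constant is exactly $0$. On the other hand, a cycle with an odd class produces a volume equal to $1/2$, and the two facts turn out to be incompatible. The argument does not rely on \cite{egs}. The cycles needed for the positive half of Theorem \ref{main} are Chern classes of semihomogeneous bundles in the sense of Mukai \cite{mukai}.

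For $k \geq 3$ our results are not a classification. The first case left open is that of $\gamma_3$ on a fourfold of type $(1,1,2,2)$. We also do not know whether the bound on $n$ in Theorem \ref{factor} can be removed once $g \geq 4$.

Section 2 recalls harmonic volume and proves the estimate. Section 3 proves the vanishing of certain volumes, and Section 4 converts it into a parity criterion for algebraic classes. Theorems \ref{main} and \ref{alldegrees} are deduced in Section 5, Theorem \ref{factor} in Section 6, and Theorem \ref{fourfolds} in Section 7.

\section{Harmonic volume}

Write $\TT = \R/\Z$, and let $\|x\|$ be the distance from $x \in \TT$ to $0$. Chains are smooth singular chains with integer coefficients. Fix $m \geq 1$, and let $t_0, \dots, t_m$ be the coordinates on $\TT^{m+1}$. Put $dt = dt_0 \wedge \dots \wedge dt_m$, and let $D$ be the union of the subtori $\{t_i = 0\}$.

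An $(m+1)$-chain $c$ in $\TT^{m+1}$ has a degree function $u_c$. This is an integer-valued $L^1$ function such that
\[\int_c \varphi \, dt = \int_{\TT^{m+1}} u_c \, \varphi \, dt\]
for all smooth $\varphi$. By Stokes' theorem, $u_c$ is almost everywhere constant on any connected open set that misses $\partial c$. Since the complement of $D$ is connected, $\int_c dt$ is an integer whenever $\partial c$ is supported in $D$. Also, every $m$-cycle is homologous to one supported in $D$. There is therefore a unique homomorphism $\vol$ from the $m$-cycles of $\TT^{m+1}$ to $\TT$ which kills the cycles supported in $D$ and satisfies $\vol(\partial c) = \int_c dt$.

Now let $T$ be a compact real torus. We regard an element of $H^1(T,\Z)$ both as a homomorphism $T \to \TT$ and as a translation invariant $1$-form.

\begin{definition}
The \emph{harmonic volume} of an $m$-cycle $z$ in $T$ with respect to $\alpha_0, \dots, \alpha_m \in H^1(T,\Z)$ is
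\[I_z(\alpha_0, \dots, \alpha_m) = \vol\big((\alpha_0, \dots, \alpha_m)_* z\big) \in \TT.\]
\end{definition}

Directly from the definition,
\begin{equation}\label{boundary}
I_{\partial c}(\alpha_0, \dots, \alpha_m) = \int_c \alpha_0 \wedge \dots \wedge \alpha_m \pmod \Z.
\end{equation}
The next lemma is standard in the language of differential characters \cite{cs}. We include a proof, since everything depends on the factor $1/2$.

\begin{lemma}\label{formal}
The function $I_z$ is additive in each variable and changes sign when two variables are exchanged. Moreover,
\[I_z(\alpha_1, \alpha_1, \alpha_2, \dots, \alpha_m) = \frac12 \int_z \alpha_1 \wedge \dots \wedge \alpha_m \pmod \Z.\]
\end{lemma}

\begin{proof}
Exchanging two coordinates preserves $D$ and changes the sign of $dt$, so it changes the sign of $\vol$.

For additivity, give $\TT^{m+2}$ coordinates $t_0, t_0', t_1, \dots, t_m$. Let $p, p', p''$ be the maps to $\TT^{m+1}$ whose first coordinates are $t_0$, $t_0'$ and $t_0 + t_0'$, and whose other coordinates are $t_1, \dots, t_m$. We must show that
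\[\vol(p''_* z) = \vol(p_* z) + \vol(p'_* z)\]
for every $m$-cycle $z$ in $\TT^{m+2}$. This holds for boundaries, because $(p'')^* dt = p^* dt + (p')^* dt$. The group $H_m(\TT^{m+2},\Z)$ is generated by the subtori on which two coordinates vanish. All three maps send such a subtorus into $D$, so both sides are zero on it.

For the last claim, the image of $z$ lies in the subtorus $\Delta = \{t_0 = t_1\}$. Inside $\Delta$ it is homologous to $\pm \int_z \alpha_1 \wedge \dots \wedge \alpha_m$ times the fundamental cycle. Chains in $\Delta$ have volume $0$. Modulo $D$, the cycle $\Delta$ bounds the region $0 \leq t_0 \leq t_1 \leq 1$, which has volume $1/2$.
\end{proof}

If $f \colon Y \to T$ is a smooth map from a closed oriented $m$-manifold, we write $I_Y$ for the harmonic volume of the image of a fundamental cycle. The following isoperimetric inequality says that a cycle of small area has small volume.

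\begin{lemma}\label{estimate}
Let $\omega_i = \bigwedge_{j \neq i} \alpha_j$ and $\mu_i = \int_Y |f^*\omega_i|$. Then
\[\|I_Y(\alpha_0, \dots, \alpha_m)\| \leq \mu_0 + \dots + \mu_m.\]
\end{lemma}

\begin{proof}
We may suppose that $\mu = \sum \mu_i$ is less than $1$. Then the integers $\int_Y f^*\omega_i$ vanish, so the image of $Y$ in $\TT^{m+1}$ is a boundary $\partial c$. Put $u = u_c$. By Stokes' theorem,
\[\left| \int u \, \frac{\partial \varphi}{\partial t_i} \, dt \right| \leq \mu_i \sup |\varphi|\]
for all smooth $\varphi$. Hence a translation in the $i$th coordinate changes $u$ by at most $\mu_i$ in the $L^1$ norm, and an arbitrary translation changes it by at most $\mu$. Averaging over all translations gives $\int |u - \bar u| \, dt \leq \mu$, where $\bar u = \int u \, dt$. But $\bar u$ reduces to $I_Y(\alpha_0, \dots, \alpha_m)$ modulo $\Z$, and $u$ takes integer values. So $|u - \bar u| \geq \|I_Y(\alpha_0, \dots, \alpha_m)\|$ almost everywhere.
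\end{proof}

\section{Cycles on very general abelian varieties}

In this section $A$ is a very general polarized abelian variety of dimension $g \geq 4$. Let $H = H^1(A,\Q)$, with the symplectic form $\psi$ given by the polarization, and let $G = \Sp(H,\psi)$. The Hodge structures of type $(1,0) + (0,1)$ on $H$ polarized by $\psi$ form the Siegel space $\HH$. To say that $A$ is very general means that its period point avoids a countable union of proper analytic subsets of $\HH$. In particular, we assume that all Hodge classes on powers of $A$ are $G$-invariant.

Let $X$ be isogenous to $A^r$, and view $\Lambda = H^1(X,\Z)$ as a lattice in $H^{\oplus r}$. The real torus underlying $X$ is $T = \Hom(\Lambda, \TT)$, and each $\tau \in \HH$ makes $T$ into an abelian variety $X_\tau$. If $\Gamma \subset G(\Q)$ is a small enough congruence subgroup, the $X_\tau$ descend to a projective abelian scheme $\XX$ over the smooth quasi-projective variety $M = \Gamma \backslash \HH$. Fix a subvariety $Z \subset X$ of dimension $e \geq 1$. Its class is $G$-invariant, so it makes sense on every fiber of $\XX$.

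\begin{lemma}\label{spread}
There are a dense Zariski open subset $M^\circ \subset M$, a connected finite \'etale cover $S_0 \to M^\circ$, a smooth projective family $\YY \to S_0$ of relative dimension $e$, and a morphism $\YY \to \XX$ over $M$, such that every fiber of $\YY$ pushes forward to the class $[Z]$.
\end{lemma}

\begin{proof}
The relative Hilbert scheme of $\XX/M$ has countably many irreducible components, each proper over $M$, and there are only countably many choices of $r$ and $\Lambda$. As $A$ is very general, $Z$ lies on a component which surjects onto $M$. All subschemes in that component have class $[Z]$. Choose an irreducible subvariety of the component which is dominant and generically finite over $M$. Let $\YY$ be the disjoint union of resolutions of those components of the universal subscheme over it which have relative dimension $e$, each repeated according to its multiplicity. After shrinking $M$, we obtain the required family by generic smoothness.
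\end{proof}

Let $S$ be a connected component of $S_0 \times_M \HH$. The preimage of $M^\circ$ in $\HH$ is the complement of a proper analytic subset, so it is connected and dense, and $S$ maps onto it. For each $s \in S$ we have a map $Y_s \to T$, and we write $I_s$ for its harmonic volume. By Ehresmann's theorem and (\ref{boundary}), the function $s \mapsto I_s(\alpha_0, \dots, \alpha_{2e})$ is continuous for fixed $\alpha_i \in \Lambda$.

Let $V = H_{2e+1}(T,\Q)$, viewed as a variation of Hodge structure and Tate twisted to have weight $-1$. As a representation of $G$, we have $V = V' \oplus V''$, where $V'$ is a sum of copies of $H$ and $V''$ contains no copy of $H$. Both summands are subvariations.

The tangent space to $\HH$ at a point is the abelian Lie algebra $\nn = \mathrm{Lie}(G)^{-1,1}$. The Gauss--Manin connection $\nabla$ induces on the graded pieces of the Hodge filtration the complexes
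\begin{equation}\label{koszul}
(V'')^{p+1,q-1} \longrightarrow (V'')^{p,q} \otimes \nn^* \longrightarrow (V'')^{p-1,q+1} \otimes {\textstyle\bigwedge^2} \nn^*,
\end{equation}
where $p + q = -1$. These are the graded pieces of the standard complex computing the Lie algebra cohomology $H^*(\nn, V''_\CC)$.

\begin{lemma}\label{exact}
If $p \geq -1$, then (\ref{koszul}) is exact in the middle, and its first map is injective.
\end{lemma}

\begin{proof}
Use the usual coordinates $\epsilon_1, \dots, \epsilon_g$ on the weight lattice, chosen so that the roots in $\nn$ are the $\epsilon_i + \epsilon_j$. For a weight $\lambda$, write $|\lambda|$ for the sum of its coordinates. A vector of weight $\lambda$ has Hodge type $(p,q)$ with $q - p = |\lambda|$.

Let $W$ be an irreducible summand of $V''_\CC$, with highest weight $\lambda_1 \geq \dots \geq \lambda_g \geq 0$. Since $-1 \in G$ acts on $V$ as $-1$, the integer $|\lambda|$ is odd. Since $W \not\simeq H_\CC$, we have $|\lambda| \geq 3$. By Kostant's theorem \cite[Thm.\ 5.14]{kostant}, $H^0(\nn,W)$ and $H^1(\nn,W)$ are irreducible representations of the Levi factor $\mathfrak{gl}_g$, with highest weights $\lambda$ and $\lambda - (2\lambda_g + 2)\epsilon_g$. So $H^0(\nn,W)$ lies in the $W^{p,q}$ with $q - p = |\lambda|$. The weights of $\nn^*$ have sum $-2$, so $H^1(\nn,W)$ comes from the $W^{p,q} \otimes \nn^*$ with $q - p = |\lambda| - 2\lambda_g$. As $g \geq 4$,
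\[|\lambda| \geq |\lambda| - 2\lambda_g \geq |\lambda|/2 > 1.\]
On the other hand, $p \geq -1$ means that $q - p \leq 1$.
\end{proof}

\begin{remark}
This is the only step that requires $g \geq 4$. It fails for $g = 3$ and $\lambda = (1,1,1)$, as it must, since the harmonic volume of a genus three curve is not constant \cite{harris}.
\end{remark}

We can now apply the argument of Green and Voisin.

\begin{lemma}\label{rigid}
If $\omega = \alpha_0 \wedge \dots \wedge \alpha_{2e}$ vanishes on $V'$, then $I_s(\alpha_0, \dots, \alpha_{2e})$ does not depend on $s \in S$.
\end{lemma}

\begin{proof}
The cycle $Y_s - [-1]_* Y_s$ is the boundary of a chain in $T$. Integrating invariant forms over this chain gives a vector $\nu(s) \in V_\R$, well defined modulo $V_\Z = H_{2e+1}(T,\Z)$. Its image under
\[V_\R/V_\Z \simeq V_\CC/(F^0 + V_\Z)\]
is the Abel--Jacobi invariant of the cycle. By (\ref{boundary}) and Lemma \ref{formal},
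\[\langle \nu(s), \omega \rangle = 2 I_s(\alpha_0, \dots, \alpha_{2e}) \pmod \Z.\]
Work locally on $S_0$, choose $\nu$ continuously, and let $\nu''$ be its component in $V''_\R$. Since $I_s$ is continuous and $S$ is connected, it is enough to show that $\nu''$ is constant.

By Griffiths' theorem \cite[Ch.\ 7]{voisin1}, the Abel--Jacobi invariants of a family of cycles form a holomorphic and horizontal section. Thus $\nu''$ is locally congruent modulo $F^0$ to a holomorphic section $\xi$ of $V'' \otimes \mathcal{O}$, with $\nabla \xi \in F^{-1} \otimes \Omega^1$. Suppose that $\nabla\xi \in F^p \otimes \Omega^1$ for some $p \geq -1$. Since $\nabla^2 = 0$, its leading term is a cocycle in (\ref{koszul}). The maps in (\ref{koszul}) have constant rank by homogeneity. So Lemma \ref{exact} lets us subtract from $\xi$ a holomorphic section of $F^{p+1} \subset F^0$ to get $\nabla \xi \in F^{p+1} \otimes \Omega^1$. After finitely many steps, $\xi$ is flat.

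The injectivity in Lemma \ref{exact} shows that $F^0$ has no non-zero flat sections, so the flat section $\xi$ is determined by $\nu''$. Changing $\nu$ by an element of $V_\Z$ changes $\xi$ by a real vector. The imaginary parts of these local sections therefore glue to a flat section of $V''_\R$ over all of $S_0$. The monodromy group of $S_0$ has finite index in $\Gamma$, so it is Zariski dense in $G$, and $G$ fixes no non-zero vector of $V$. Hence $\xi$ is real. Since $V_\R \cap F^0 = 0$, we conclude that $\nu'' = \xi$.
\end{proof}

\begin{proposition}\label{vanish}
Let $U \subset H$ be an isotropic subspace. If $\alpha_0, \alpha_1 \in \Lambda \cap U^{\oplus r}$ and $\alpha_2, \dots, \alpha_{2e} \in \Lambda \cap (U^\perp)^{\oplus r}$, then $I_s(\alpha_0, \dots, \alpha_{2e}) = 0$ for all $s \in S$.
\end{proposition}

\begin{proof}
Write $H = U \oplus H_0 \oplus U'$, where $U'$ is an isotropic subspace dual to $U$ and $H_0 = (U \oplus U')^\perp$. For $t > 0$, let $\rho(t) \in G(\R)$ act on the three summands by $t$, $1$ and $t^{-1}$. As $t \to 0$, every $\rho(t)\alpha_i$ stays bounded, while $\rho(t)\alpha_0$ and $\rho(t)\alpha_1$ are $O(t)$. So $\omega = \alpha_0 \wedge \dots \wedge \alpha_{2e}$ is a sum of eigenvectors for $\rho$ of weight at least $2$. The weights of $\rho$ on $V'$ lie in $\{-1,0,1\}$, so $\omega$ vanishes on $V'$. By Lemma \ref{rigid}, the volume in question is a constant $I \in \TT$.

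For $\tau \in \HH$, let $|\cdot|_\tau$ be the Hodge norm on $\Lambda_\R = H_\R^{\oplus r}$. This is the cotangent space of $T$, so we get a flat K\"ahler metric on $X_\tau$. Its K\"ahler form $\kappa$ is the $2$-form dual to $\psi^{\oplus r}$, and does not depend on $\tau$. On any complex $e$-plane the volume form is $\kappa^e/e!$. So if $s \in S$ lies above $\tau$, Lemma \ref{estimate} gives
\begin{equation}\label{bound}
\|I\| \leq \left( \int_Z \frac{\kappa^e}{e!} \right) \sum_{i=0}^{2e} \, \prod_{j \neq i} |\alpha_j|_\tau.
\end{equation}
The image of $S$ is dense, so (\ref{bound}) holds for every $\tau \in \HH$.

Fix $\tau_0$ and take $\tau = \rho(t)^{-1}\tau_0$, so that $|\alpha_j|_\tau = |\rho(t)\alpha_j|_{\tau_0}$. Each product in (\ref{bound}) involves $\alpha_0$ or $\alpha_1$, and so tends to $0$ with $t$. Hence $I = 0$.
\end{proof}

\section{A parity criterion}

We keep the notation of Section 3. The link between Proposition \ref{vanish} and Lemma \ref{formal} is the following identity, in which $\Z^3$ has its standard basis $e_1, e_2, e_3$ and dot product.

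\begin{lemma}\label{identity}
Let $\Phi \colon \Z^3 \times \Z^3 \times \Z^3 \to \TT$ be trilinear, with $\Phi(u,v,w) = -\Phi(v,u,w)$. Suppose that $\Phi(u,v,w) = 0$ whenever $u \cdot w = v \cdot w = 0$. Then $\Phi(e_1,e_1,e_1) = 0$.
\end{lemma}

\begin{proof}
Put $\Phi_{ijk} = \Phi(e_i,e_j,e_k)$, which is zero unless $k \in \{i,j\}$. If $i, j, k$ are distinct, then
\[0 = \Phi(e_i,\, e_j + e_k,\, e_j - e_k) = \Phi_{ijj} - \Phi_{ikk}.\]
So there are $\eta_i \in \TT$ with $\Phi_{ijj} = -\Phi_{jij} = \eta_i$ for all $j \neq i$. Now
\begin{align*}
0 &= \Phi(e_1 + e_2,\, e_1 + e_3,\, e_1 - e_2 - e_3)\\
&= \Phi_{111} + (\Phi_{131} - \Phi_{133}) + (\Phi_{211} - \Phi_{212}) - (\Phi_{232} + \Phi_{233})\\
&= \Phi_{111} + (-\eta_3 - \eta_1) + (\eta_2 + \eta_1) - (-\eta_3 + \eta_2)\\
&= \Phi_{111}. \qedhere
\end{align*}
\end{proof}

For elements $\alpha = (\alpha^1, \dots, \alpha^r)$ and $\beta = (\beta^1, \dots, \beta^r)$ of $H^{\oplus r}$, let $[\alpha,\beta]$ denote the $r \times r$ matrix with entries $\psi(\alpha^i, \beta^j)$.

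\begin{theorem}\label{criterion}
Let $A$ be very general of dimension $g \geq 4$, let $X$ be isogenous to $A^r$, and let $e \geq 1$. Suppose that $a_1, a_2, a_3$, $b_1, b_2, b_3$ and $c_1, \dots, c_{2e-2}$ in $H^1(X,\Z)$ satisfy
\[[a_i,a_j] = 0, \qquad [a_i,c_l] = 0, \qquad [a_i,b_j] = \delta_{ij} Q\]
for all $i,j,l$ and some matrix $Q$. Then
\[\int_Z a_1 \wedge b_1 \wedge c_1 \wedge \dots \wedge c_{2e-2}\]
is even for every algebraic cycle $Z$ of dimension $e$ on $X$.
\end{theorem}

\begin{proof}
By linearity we may take $Z$ to be a subvariety. Form the family of Lemma \ref{spread}, and choose any $s \in S$. For $u \in \Z^3$, put $a(u) = \sum u_i a_i$ and $b(u) = \sum u_i b_i$, and define
\[\Phi(u,v,w) = I_s\big(a(u), a(v), b(w), c_1, \dots, c_{2e-2}\big).\]
By Lemma \ref{formal}, this is trilinear and skew in $u$ and $v$.

Suppose that $u \cdot w = v \cdot w = 0$, and let $U \subset H$ be the span of the components of $a(u)$ and $a(v)$. Our hypotheses imply that $U$ is isotropic, and that the components of $b(w)$ and of the $c_l$ lie in $U^\perp$. So $\Phi(u,v,w) = 0$ by Proposition \ref{vanish}, and Lemma \ref{identity} gives $\Phi(e_1,e_1,e_1) = 0$. Since $Y_s$ has class $[Z]$, Lemma \ref{formal} says that $\Phi(e_1,e_1,e_1)$ is half of the integral in the statement, modulo $\Z$.
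\end{proof}

\section{The minimal classes}

Let $(A,L)$ have type $(d_1, \dots, d_g)$. Choose a basis $x_1, y_1, \dots, x_g, y_g$ of $H^1(A,\Z)$ such that $c_1(L) = \sum d_i \theta_i$, where $\theta_i = x_i \wedge y_i$. Then
\begin{equation}\label{expand}
\gamma_k = \sum_{i_1 < \dots < i_k} \frac{d_{i_1} \cdots d_{i_k}}{d_1 \cdots d_k} \, \theta_{i_1} \cdots \theta_{i_k}.
\end{equation}
The form $\psi$ is dual to $c_1(L)$. Thus the planes $\langle x_i, y_i \rangle$ are mutually orthogonal, and we normalize $\psi$ so that $\psi(x_i,y_i) = 1/d_i$.

\begin{proof}[Proof of Theorem \ref{alldegrees}]
Suppose that $N\gamma_k$ is the class of a cycle $Z$, of dimension $e = g - k$. We apply Theorem \ref{criterion} to $X = A$, with
\[(a_1,a_2,a_3) = (x_{k+1},\, x_k,\, x_{k-1}), \qquad (b_1,b_2,b_3) = \left( \frac{d_{k+1}}{d_{k-1}} y_{k+1},\, \frac{d_k}{d_{k-1}} y_k,\, y_{k-1} \right).\]
Then $\psi(a_i,a_j) = 0$ and $\psi(a_i,b_j) = \delta_{ij}/d_{k-1}$. For the $c_l$ we take the $2e - 2$ classes $x_i, y_i$ with $i \geq k+2$. By (\ref{expand}), the integral in Theorem \ref{criterion} equals
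\[N \frac{d_{k+1}}{d_{k-1}} \int_A \gamma_k \, \theta_{k+1} \cdots \theta_g = N \frac{d_{k+1}}{d_{k-1}}.\]
This integer is even, so if $d_{k+1}/d_{k-1}$ is odd then $N$ is even.
\end{proof}

The construction of cycles needs no genericity assumption.

\begin{proposition}\label{construct}
Let $(A,L)$ be any polarized abelian variety of dimension $g \geq 3$. Then $2\gamma_2$ is algebraic. If $d_3/d_1$ is even, then so is $\gamma_2$.
\end{proposition}

\begin{proof}
Enlarge the lattice $H^1(A,\Z)$ by replacing the basis vectors $x_1$ and $x_2$ with $(d_1/d_3)x_1$ and $(d_2/d_3)x_2$. The new lattice is $H^1(A',\Z)$ for an isogeny $\pi \colon A' \to A$ of degree
\[\delta = \frac{d_3^2}{d_1d_2}.\]
We use $\pi^*$ to identify the rational cohomology of $A$ with that of $A'$, so that $\pi_*$ is multiplication by $\delta$. The Hodge class $h = c_1(L)/d_3$ is integral on $A'$, so it equals $c_1(L')$ for a line bundle $L'$. Hence
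\[\pi_*\big(c_1(L')^2\big) = \delta h^2 = 2\gamma_2\]
is algebraic.

Now consider the vector bundle $\mathcal{E} = \pi_* L'$. Its pullback to $A'$ is the direct sum of the $\delta$ translates of $L'$ by $\ker \pi$, so its total Chern class is $(1+h)^\delta$. As $H^4(A,\Z)$ is torsion-free,
\[c_2(\mathcal{E}) = \binom{\delta}{2} h^2 = (\delta - 1)\gamma_2.\]
If $d_3/d_1$ is even, then $\delta - 1$ is odd, and $\gamma_2$ is an integral combination of $c_2(\mathcal{E})$ and $2\gamma_2$.
\end{proof}

Proposition \ref{construct} and the case $k = 2$ of Theorem \ref{alldegrees} together give Theorem \ref{main}.

\section{Factors of Jacobians}

Let $B$ be isogenous to $A^n$, and view $P = H^1(B,\Z)$ as a lattice in $H^{\oplus n}$. Then the Hodge structure $H^1(\hat B,\Z)$ is the dual lattice $P^\vee \subset H^{\oplus n}$ for the pairing
\[\langle a, b \rangle = \sum_l \psi(a^l, b^l).\]
This pairing is the trace of the $n \times n$ matrix $[a,b]$. The lattice $P$ need not be a direct sum of lattices in $H$, so some work is needed to find classes to which Theorem \ref{criterion} applies.

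\begin{lemma}\label{frame}
If $g > n(2n+1)$, there are $a_1, a_2, a_3 \in P$ and $b_1, b_2, b_3 \in P^\vee$ such that $[a_i,a_j] = 0$ and $[a_i,b_j] = \delta_{ij}Q$, where $Q$ is a matrix whose trace is an odd integer.
\end{lemma}

\begin{proof}
We first construct $u_i = (w_i, 0, \dots, 0) \in P$ and $v_i \in P^\vee$, for $1 \leq i \leq 2n+1$, such that $\langle u_i, v_i \rangle$ is odd and
\[[u_i,u_j] = [u_i,v_j] = 0 \quad \text{for } i \neq j.\]
Suppose that $j$ pairs have been chosen, where $0 \leq j \leq 2n$. Let $U \subset H$ be the span of $w_1, \dots, w_j$. Let $W \subset H$ be the subspace orthogonal to $U$ and to all components of $v_1, \dots, v_j$. Consider the saturated sublattices
\[P_1 = P \cap (W \oplus 0 \oplus \dots \oplus 0) \qquad \text{and} \qquad P_2 = P \cap U^{\oplus n}.\]
Since $2g > j(2n+1)$, we have
\[\mathrm{rk}\, P_1 \geq 2g - j(n+1) > jn \geq \mathrm{rk}\, P_2.\]
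Comparing their images in $P/2P$, we find $u_{j+1} \in P_1$ which is not in $P_2 + 2P$. As $P/P_2$ is free, there is a $v_{j+1} \in P^\vee$ which annihilates $P_2$ and takes an odd value on $u_{j+1}$. The first condition says that the components of $v_{j+1}$ are orthogonal to $U$. This completes the induction.

Put $Q_i = [u_i,v_i]$. These $2n+1$ matrices have odd trace and vanish outside the first row, so they lie in a $\Q$-vector space of dimension $n$. By Nakayama's lemma, any finite family in such a space has a subfamily with at most $n$ members which spans the same $\Z_{(2)}$-module. Choose the index set $J_1$ of such a subfamily among all the $Q_i$, and then choose $J_2$ in the same way among the remaining ones. At least one index $i_0$ is left over, and we put $J_3 = \{i_0\}$.

By construction, $Q_{i_0}$ lies in the $\Z_{(2)}$-span of $\{Q_i : i \in J_k\}$ for each $k = 1,2,3$. Clearing denominators, we obtain an odd multiple $Q$ of $Q_{i_0}$ and integers $m_i$ such that $Q = \sum_{i \in J_k} m_i Q_i$ for each $k$. The sets $J_k$ are disjoint, so we may take
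\[a_k = \sum_{i \in J_k} u_i \qquad \text{and} \qquad b_k = \sum_{i \in J_k} m_i v_i. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
The hypothesis implies that $g \geq 4$. Let $X = B \times \hat B$, so that $H^1(X,\Z) = P \oplus P^\vee \subset H^{\oplus 2n}$. Suppose that $Z$ is an algebraic one-cycle on $X$ such that
\begin{equation}\label{cross}
\int_Z a \wedge b = N \langle a,b \rangle \qquad \text{for all } a \in P,\ b \in P^\vee.
\end{equation}
The classes in Lemma \ref{frame}, viewed in $H^1(X,\Z)$, satisfy the hypotheses of Theorem \ref{criterion} with $e = 1$. So $N\langle a_1,b_1 \rangle$ is even, and hence $N$ is even.

The pairing between $P$ and $P^\vee$ defines an integral Hodge class in $H_2(X,\Z)$ which satisfies (\ref{cross}) with $N = 1$. This class is therefore not algebraic, which proves the second claim.

For the first claim, suppose that multiplication by $N$ factors as
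\[B \stackrel{i}{\longrightarrow} J \stackrel{p}{\longrightarrow} B,\]
where $J$ is the product of the Jacobians of the components of a smooth projective curve $C$. Identify $J$ with $\hat J$, and compose an Abel--Jacobi map $C \to J$ with $(p, \hat\imath) \colon J \to X$. A class $a \in P$ pulls back to $p^*a \in H^1(C,\Z)$. A class $b \in P^\vee = H_1(B,\Z)$ pulls back, up to a fixed sign, to the Poincar\'e dual of $i_*b \in H_1(C,\Z)$. Their cup product is $\pm a(p_* i_* b) = \pm N \langle a,b \rangle$. So the image of $C$, or its negative, satisfies (\ref{cross}), and $N$ is even.
\end{proof}

\section{The case $g = 4$}

Let $C \to C_0$ be a double cover of a curve of genus three, branched at four points. Its Prym variety is a four-dimensional subvariety of the Jacobian of $C$, on which the theta divisor induces a polarization of type $(1,2,2,2)$. By work of Bardelli--Ciliberto--Verra \cite{bcv} and Nagaraj--Ramanan \cite{nr}, the general polarized abelian fourfold of type $(1,2,2,2)$ arises in this way.

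\begin{proof}[Proof of Theorem \ref{fourfolds}]
Consider the alternating form
\[E(\alpha,\beta) = \int_A \gamma_3 \wedge \alpha \wedge \beta\]
on $H$. By (\ref{expand}), we have $E = d_4 \psi$, so that $E(x_i,y_i) = d_4/d_i$. This is even for $i \leq 3$. We may therefore enlarge $H^1(A,\Z)$ to a lattice $\Lambda'$ by replacing $x_i$ with $(2d_i/d_4)x_i$ for $i \leq 3$, and $E$ has type $(1,2,2,2)$ on $\Lambda'$.

Up to a Tate twist, $(\Lambda', E)$ is the first homology of a very general polarized fourfold of type $(1,2,2,2)$, and hence of a Prym variety as above. We obtain an embedding of Hodge structures $\Lambda' \to H^1(C,\Z)$ under which the cup product restricts to $E$. The composite
\[H^1(A,\Z) \subset \Lambda' \longrightarrow H^1(C,\Z)\]
is induced by a morphism $f \colon C \to A$. Then $\int_C f^*(\alpha \wedge \beta) = E(\alpha,\beta)$ for all $\alpha$ and $\beta$, which says that $f_*[C] = \gamma_3$.

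If $d_3/d_1$ is even, then $\gamma_2$ is algebraic by Proposition \ref{construct}. The remaining minimal classes are those of $A$, of a divisor, and of a point.
\end{proof}

\begin{thebibliography}{BCV}

\bibitem[BCV]{bcv}
F.\ Bardelli, C.\ Ciliberto, and A.\ Verra, Curves of minimal genus on a general abelian variety, {\it Compositio Math.} {\bf 96} (1995), 115--147.

\bibitem[BG]{bg}
T.\ Beckmann and O.\ de Gaay Fortman, Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, {\it Compos.\ Math.} {\bf 159} (2023), 1188--1213.

\bibitem[CS]{cs}
J.\ Cheeger and J.\ Simons, Differential characters and geometric invariants, in {\it Geometry and topology}, Lecture Notes in Math.\ {\bf 1167}, Springer, 1985, 50--80.

\bibitem[EGS]{egs}
P.\ Engel, O.\ de Gaay Fortman, and S.\ Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, preprint, arXiv:2507.15704 (2025).

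\bibitem[GS]{gs}
O.\ de Gaay Fortman and S.\ Schreieder, Abelian varieties with no power isogenous to a Jacobian, {\it Compos.\ Math.} {\bf 161} (2025).

\bibitem[Gra]{grabowski}
C.\ Grabowski, {\it On the integral Hodge conjecture for 3-folds}, PhD thesis, Duke University, 2004.

\bibitem[Gre]{green}
M.\ Green, Griffiths' infinitesimal invariant and the Abel--Jacobi map, {\it J.\ Differential Geom.} {\bf 29} (1989), 545--555.

\bibitem[H]{harris}
B.\ Harris, Harmonic volumes, {\it Acta Math.} {\bf 150} (1983), 91--123.

\bibitem[K]{kostant}
B.\ Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, {\it Ann.\ of Math.} {\bf 74} (1961), 329--387.

\bibitem[Ma]{mattuck}
A.\ Mattuck, Cycles on abelian varieties, {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 9} (1958), 88--98.

\bibitem[Mu]{mukai}
S.\ Mukai, Semi-homogeneous vector bundles on an abelian variety, {\it J.\ Math.\ Kyoto Univ.} {\bf 18} (1978), 239--272.

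\bibitem[NR]{nr}
D.\ S.\ Nagaraj and S.\ Ramanan, Polarisations of type $(1,2,\dots,2)$ on abelian varieties, {\it Duke Math.\ J.} {\bf 80} (1995), 157--194.

\bibitem[No]{nori}
M.\ V.\ Nori, Algebraic cycles and Hodge theoretic connectivity, {\it Invent.\ Math.} {\bf 111} (1993), 349--373.

\bibitem[V1]{voisin1}
C.\ Voisin, {\it Hodge theory and complex algebraic geometry II}, Cambridge Univ.\ Press, 2003.

\bibitem[V2]{voisin2}
C.\ Voisin, Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map, {\it Pure Appl.\ Math.\ Q.} {\bf 20} (2024).

\end{thebibliography}
\end{document}
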